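\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage[nameinlink,noabbrev]{cleveref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\Delta}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\YY}{\mathcal Y}
\newcommand{\dd}{\mathrm d}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Rea}{\operatorname{Re}}
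\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\udim}{\overline{\dim}_{\mathrm M}\,}
\title{A dimension gap for bounded domains covering compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $D\subset\C^n$ be a bounded domain that covers a compact manifold and has
discrete automorphism group. We prove that there is $\epsilon>0$ such that the
boundary of every bounded domain biholomorphic to $D$ has upper Minkowski
dimension at least $2n-1+\epsilon$. This gives an analogue of Bowen's dichotomy
in several complex variables: a bounded domain that covers a compact manifold,
and whose universal cover is not a product, is either symmetric or has fractal
boundary in every bounded realization. In complex dimension two, the ball and
the bidisc are the only simply connected bounded domains that cover a compact
surface and have a boundary of Minkowski dimension three.
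\end{abstract}
\maketitle

\section{Introduction}\label{sec:int}

Let $D\subset\C^n$ be a bounded domain. We assume throughout that $D$
\emph{covers a compact manifold}, that is,
\[
 M=D/G\quad\text{is compact}
\]
for some discrete subgroup $G\subset\Aut(D)$ acting freely. A \emph{bounded
realization} of $D$ is a bounded domain in $\C^n$ biholomorphic to $D$.
Bounded symmetric domains cover compact manifolds \cite{Borel}, and their
Harish-Chandra realizations are convex. Teichm\"uller theory supplies examples
of another kind. By simultaneous uniformization, the universal cover of a
Kodaira fibration is a bounded domain in $\C^2$ fibered by quasidiscs
\cite{Bers,Gri}, and Shabat \cite{Sha} showed that its automorphism group is
discrete. We study how irregular the bounded realizations of a nonsymmetric
domain have to be.

The classical obstructions assume smoothness or convexity. Wong \cite{Wong} and
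Rosay \cite{Ros} proved that $D$ is biholomorphic to the ball if $\partial D$
is $C^2$, and Zimmer \cite{Zim} weakened this to $C^{1,1}$. Frankel \cite{Fra1}
proved that $D$ is symmetric if it is convex. Pu and Wang \cite{PW1,PW2} treated
piecewise smooth boundaries, allowing quotients of finite volume. For
Teichm\"uller space, Gupta and Seshadri \cite{GS} ruled out locally strictly
convex boundary points. Liu, Pu and Wang \cite{LPW} ruled out locally convex
$C^2$ patches and, in dimension two, all locally convex points.

These results do not measure the size of the boundary. In the plane, Bowen
\cite{Bow} proved that the limit set of a quasi-Fuchsian closed surface group is
either a round circle or has Hausdorff dimension greater than one. Hence the
standard realization of the universal cover of a Kodaira fibration has fractal
boundary. This says nothing about other realizations, since a biholomorphism
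need not respect the boundary. Indeed, a Riemann map straightens any single
quasidisc. We are led to the following question.

\begin{problem}
If $D$ is not symmetric, must the boundary of every bounded realization of $D$
have dimension strictly greater than $2n-1$?
\end{problem}

We give a positive answer, for the upper Minkowski dimension $\udim$, when $D$
has no continuous symmetries. The gap is uniform over all realizations.

\begin{theorem}\label{thm:main}
Suppose that $\Aut(D)$ is discrete. Then there is $\epsilon>0$ such that every
bounded realization $D'$ of $D$ satisfies
\[
 \int_{D'}\frac{\dd V(z)}{\dist(z,\partial D')^{1-\epsilon}}=\infty .
\]
In particular, $\udim\partial D'\ge2n-1+\epsilon$.
\end{theorem}

Together with the splitting theorem of Nadel and Frankel, this yields a
dichotomy.

\begin{corollary}\label{cor:dichotomy}
Suppose that the universal cover of $D$ is not a product of two complex
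manifolds of positive dimension. Then exactly one of the following holds:
\begin{enumerate}
 \item $D$ is biholomorphic to a bounded symmetric domain;
 \item there is $\epsilon>0$ such that $\udim\partial D'\ge2n-1+\epsilon$ for
 every bounded realization $D'$ of $D$.
\end{enumerate}
\end{corollary}

For universal covers of surfaces no irreducibility assumption is needed.

\begin{corollary}\label{cor:two}
If $D\subset\C^2$ is simply connected, then either $D$ is biholomorphic to the
ball or the bidisc, or there is $\epsilon>0$ such that
$\udim\partial D'\ge3+\epsilon$ for every bounded realization $D'$. The second
alternative holds for the universal cover of every Kodaira fibration.
\end{corollary}

There is also a statement about Hausdorff measure. A domain is
\emph{polynomially convex} if it contains the polynomial hull of each of its
compact subsets.

\begin{corollary}\label{cor:measure}
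If $\Aut(D)$ is discrete, then the boundary of every polynomially convex bounded
realization of $D$ has infinite $(2n-1)$-dimensional Hausdorff measure.
\end{corollary}

We do not prove a gap for the Hausdorff dimension, nor for the product of a
symmetric and a nonsymmetric domain. Compactness of $M$ is used to prevent loss
of mass in \Cref{prop:measure}, so Teichm\"uller space itself is not covered.

As in \cite{Fra1}, the aim of the proof is to produce a one-parameter group of
automorphisms. Since there is no regular boundary point at which to rescale, we
rescale at all points of an orbit and average, in the manner of Patterson
\cite{Pat} and Sullivan \cite{Sul}. We keep track only of a twisted vector field
that records the slices of the realization by parallel complex lines. If there
is no gap, the limit slices form a family of planar domains invariant under
translations and dilations, similar in spirit to the self-similar distributions
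of \cite{Zah,Fur}. Using David's solution of Vitushkin's conjecture \cite{Dav},
we show that these domains are half-planes. Translation parallel to their edges
is the required flow.

\Cref{sec:pre} collects the results that we quote. The planar rigidity statement
is proved in \Cref{sec:planar}, and the limit family is constructed in
\Cref{sec:limit}. In \Cref{sec:flow} we pass from half-planes to automorphisms.
\Cref{thm:main} and its corollaries are deduced in \Cref{sec:proof}.

\section{Preliminaries}\label{sec:pre}
\subsection{Notation}
\begin{enumerate}
 \item We write $\D(\xi,r)=\{t\in\C:|t-\xi|<r\}$ and $\R_+=(0,\infty)$.
 Half-planes are open. Lebesgue measure is $\dd A$ on $\C$ and $\dd V$ on
 $\C^n$. Hausdorff measure is $\HH^s$, and \emph{length} means $\HH^1$. For a
 compact set $E\subset\C^n$,
 \[
  \udim E=2n-\liminf_{r\to0}\frac{\log V\{z:\dist(z,E)<r\}}{\log r}.
 \]

 \item Let $\pi:\Omega\to D$ be the universal covering. Let $\Gamma$ and
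 $\Lambda$ be the deck groups of $\Omega$ over $M$ and over $D$. Thus $\Lambda$
 is normal in $\Gamma$ and $\Gamma/\Lambda=G$. Fix a relatively compact Borel
 fundamental domain $P\subset\Omega$ for $\Gamma$ with nonempty interior.

 \item We use $\pi$ as local coordinates on $\Omega$. Holomorphic vector fields
 are then elements of $\OO(\Omega,\C^n)$, and $\dd V$, $\dv$ and Jacobian
 matrices refer to these coordinates. A vector field is \emph{complete} if its
 flow exists for all real times.

 \item Fix a Hermitian metric on $M$. We write $\|\cdot\|$ for its pullback to
 $\Omega$, to $D$, or to a biholomorphic image of $D$. These metrics are
 complete. The Euclidean norm is $|\cdot|$.
\end{enumerate}

\subsection{Holomorphic maps and the splitting theorem}

\begin{lemma}\label{lem:metric}
The domain $D$ is pseudoconvex and has the following properties.
\begin{enumerate}
 \item There is $C$ such that $\|\phi'(t)\|\le C/\dist(t,\partial U)$ for every
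 domain $U\subset\C$ and every holomorphic map $\phi:U\to D$. A sequence of such
 maps whose values at one point converge in $D$ has a subsequence converging
 locally uniformly to a map into $D$.
 \item Let $E$ be a relatively closed set of zero length in a planar domain $N$,
 or a proper analytic subset of a connected complex manifold $N$. Every
 holomorphic map $\phi:N\setminus E\to D$ extends to a holomorphic map $N\to D$.
\end{enumerate}
\end{lemma}
\begin{proof}
For tangent vectors $v$ of $D$ we have
\begin{equation}\label{eq:cara}
 \|v\|\le C\sup\{|\dd f(v)|:f\in\OO(D),\ |f|\le1\}.
\end{equation}
Indeed, this holds over $\pi(\overline P)$ because the coordinate functions are
bounded, and both sides are $G$-invariant. Cauchy's estimate, completeness and
the Arzel\`a--Ascoli theorem give (1). In particular $D$ is taut, hence
pseudoconvex \cite{Kob}.

In (2), each function $f\circ\phi$ with $|f|\le1$ extends across $E$, by the
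theorem of Painlev\'e or of Riemann. By \eqref{eq:cara}, $\|\dd\phi\|$ is locally
bounded near $E$. Almost every segment in a coordinate ball misses $E$, so
$\phi$ is Lipschitz near each point of $E$. It extends by completeness.
\end{proof}

The Bergman kernel of $D$ shows that the canonical bundle of $M$ is ample. The
following theorem of Nadel \cite{Nad} and Frankel \cite{Fra2} therefore applies.

\begin{theorem}\label{thm:split}
A finite cover of $M$ is biholomorphic to a product
$(\Omega_1/\Gamma_1)\times(\Omega_2/\Gamma_2)$, where $\Omega_1$ is a bounded
symmetric domain and $\Omega_2$ is simply connected with $\Aut(\Omega_2)$
discrete. Either factor may be a point.
\end{theorem}

\begin{lemma}\label{lem:descend}
Let $X\ne0$ be a complete holomorphic vector field on $\Omega$ such that
$X\circ\lambda\in\R_+X$ for all $\lambda\in\Lambda$. Then $X$ descends to $D$,
so $\Aut(D)$ is not discrete. If moreover $\Omega$ is not a product, then $D$ is
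biholomorphic to a bounded symmetric domain.
\end{lemma}
\begin{proof}
By Cartan's theorem on products \cite{Kob}, the complete holomorphic vector
fields on $\Omega=\Omega_1\times\Omega_2$ form the Lie algebra $\mathfrak g$ of
$\Aut(\Omega_1)$. It is semisimple without compact factors. Let $L$ be the
Zariski closure of the image of $\Lambda$ in $\Aut(\mathfrak g)$. Its Lie
algebra $\mathfrak l\subset\mathfrak g$ is invariant under the lattice
$\Gamma_1$, so it is an ideal by the Borel density theorem. The group $L$
preserves the line $\R X$. Since $\mathfrak l$ is semisimple, it annihilates
$X$. As $L$ has finitely many components, the multipliers of $\Lambda$ on $X$
form a finite subgroup of $\R_+$, and are all $1$.

If $\Omega$ is not a product, then $\Omega=\Omega_1$ and $\mathfrak g$ is
simple. Hence $\mathfrak l=0$. Since $\Aut(\Omega)$ acts faithfully on
$\mathfrak g$, the group $\Lambda$ is finite. It then has a fixed point in
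$\Omega$, and so is trivial.
\end{proof}

\subsection{Planar sets of finite length}
Let $E\subset\C$ be closed, $\xi\in E$ and $\eta>0$. Define
$R_\eta(E,\xi)\in[0,\infty]$ as the supremum of all $R\ge0$ with the following
property: for every $0<r<R$ there is a real line $\ell$ through $\xi$ such that
\begin{equation}\label{eq:flat}
 \begin{gathered}
 \HH^1\bigl(E\cap\D(\xi,r)\bigr)\ge(2-\eta)r,\\
 \HH^1\{t\in E\cap\D(\xi,r):\dist(t,\ell)>\eta r\}\le\eta r.
 \end{gathered}
\end{equation}

\begin{theorem}\label{thm:gmt}
Let $E\subset\C$ be a closed set of locally finite length.
\begin{enumerate}
 \item Almost every real line meets $E$ only at points $\xi$ such that
 $R_\eta(E,\xi)>0$ for all $\eta>0$.
 \item If $E$ is compact and almost every real line misses $E$, then for every
 open set $O\supset E$, bounded holomorphic functions on $O\setminus E$ extend
 holomorphically to $O$.
\end{enumerate}
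\end{theorem}

Part (1) is due to Besicovitch: $E$ has density one and an approximate tangent
at almost every point of its rectifiable part, and almost every line misses its
purely unrectifiable part \cite[Chapters 15--18]{Mat}. Part (2) is David's
theorem \cite{Dav}.

\section{Invariant families of planar domains}\label{sec:planar}

A \emph{scaling system} consists of a $\sigma$-finite standard Borel measure
space $(W,m)$, a domain $U_\omega\subset\C$ containing $0$ for each
$\omega\in W$, a point $t\cdot\omega\in W$ for each $t\in U_\omega$, and an
action $(c,\omega)\mapsto c\star\omega$ of $\C^*$ on $W$. We require these data
to be Borel and to satisfy the following conditions.
\begin{enumerate}
 \item[(S1)] $U_{t\cdot\omega}=U_\omega-t$. For fixed $t$, the map
 $\omega\mapsto t\cdot\omega$ is a measure-preserving bijection from
 $\{\omega:t\in U_\omega\}$ onto $\{\omega:-t\in U_\omega\}$.
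 \item[(S2)] $U_{c\star\omega}=cU_\omega$, and $m(c\star B)=|c|\,m(B)$ for
 Borel sets $B\subset W$.
 \item[(S3)] $m\{\delta\le1\}<\infty$, where
 $\delta(\omega)=\dist(0,\partial U_\omega)$.
\end{enumerate}
Note that (S2) and (S3) give $m\{\delta\le r\}=C_0r$ with $C_0<\infty$.

\begin{proposition}\label{prop:half}
Suppose that almost every domain of a scaling system carries a nonconstant
bounded holomorphic function. Then almost every $U_\omega$ is a half-plane
minus a relatively closed set of zero length.
\end{proposition}

We prepare the proof with two lemmas.

\begin{lemma}\label{lem:length}
For almost every $\omega$, the set $\partial U_\omega$ has locally finite
length.
\end{lemma}
\begin{proof}
Fix $R>0$. Let $A_r(\omega)$ be the area of the set of
$t\in U_\omega\cap\D(0,R+2)$ with $\dist(t,\partial U_\omega)<r$. By Fubini's
theorem and (S1),
\[
 \int_WA_r\,\dd m
 =\int_{\D(0,R+2)}m\{\omega:t\in U_\omega,\ \delta(t\cdot\omega)<r\}\,\dd A(t)
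 \le C_Rr.
\]
By Fatou's lemma, $\liminf_{r\to0}A_r(\omega)/r<\infty$ for almost every
$\omega$. Fix such an $\omega$ and write $U=U_\omega$. The coarea formula gives
$L<\infty$ and $r_k\to0$ such that the open sets
$G_k=\{t\in U:\dist(t,\partial U)>r_k\}$ satisfy
\[
 \HH^1\bigl(\partial G_k\cap\D(0,R+2)\bigr)\le L.
\]

Put $E=\partial U\cap\D(0,R)$, and let $s\in(0,1)$ be small. Since $U$ is
connected, it contains a compact connected set $K$ of diameter greater than $2s$
such that $\dist(\xi,K)<s/2$ for every $\xi\in E$. Choose $k$ with
$K\subset G_k$. For $\xi\in E$, consider the infimum of the radii of the circles
centered at $\xi$ and contained in $G_k$. Let $\rho=\rho(\xi)>0$ be the smaller
of this number and $s$. We claim that
\begin{equation}\label{eq:circle}
 \HH^1\bigl(\partial G_k\cap\D(\xi,2\rho)\bigr)\ge\rho/2.
\end{equation}

No circle about $\xi$ with radius in $(\rho/2,\rho)$ lies in $G_k$. If all these
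circles meet $G_k$, then they all meet $\partial G_k$, and \eqref{eq:circle}
follows. This is the case when $\rho=s$, because they all meet $K$. Otherwise
one of them is disjoint from $G_k$, and $\rho<s$. Then some circle about $\xi$
with radius in $[\rho,2\rho)$ lies in $G_k$. Every radial segment between these
two circles meets $\partial G_k$. Radial projection onto the inner circle does
not increase length, so \eqref{eq:circle} holds again.

By the Vitali covering lemma, there are disjoint discs $\D(\xi_i,2\rho_i)$ of
this kind whose fivefold enlargements cover $E$. The enlargements have diameter
at most $20s$, and their diameters sum to at most $40L$ by \eqref{eq:circle}.
Letting $s\to0$ gives $\HH^1(E)\le40L$.
\end{proof}

Let $T(\omega)=\sup\{t>0:[0,t]\subset U_\omega\}$. If it is finite, then it is a
point of $\partial U_\omega$. The next lemma says that no finite scale can be
attached to this point.

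\begin{lemma}\label{lem:noscale}
Let $\eta>0$. For almost every $\omega$ with $T(\omega)<\infty$, the number
$R(\omega)=R_\eta(\partial U_\omega,T(\omega))$ is $0$ or $\infty$.
\end{lemma}
\begin{proof}
The function $R$ is measurable for the completion of $m$, since its sublevel
sets are projections of Borel sets. For $t>0$ and an interval $I\subset\R_+$,
put
\[
 N(t,I)=m\{T\le t,\ R\in I\}.
\]
For an integer $j\ge0$, the map $\omega\mapsto(jt)\cdot\omega$ sends
$\{jt<T\le(j+1)t,\ R\in I\}$ into $\{T\le t,\ R\in I\}$. Hence
$N(2^kt,I)\le2^kN(t,I)$ for $k\ge0$. By (S2) we also have
$N(ct,cI)=cN(t,I)$ for $c>0$. It follows that
\[
 N(1,2^kI)=2^kN(2^{-k},I)\ge N(1,I).
\]
Take $I=[b,2b)$ with $b>0$. The intervals $2^kI$ are disjoint and $T\ge\delta$,
so
\[
 \sum_{k\ge0}N(1,2^kI)\le m\{\delta\le1\}<\infty.
\]
Thus $N(1,I)=0$. By scaling, $N(t,I)=0$ for all $t$ and $b$.
\end{proof}

\begin{proof}[Proof of \Cref{prop:half}]
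For fixed $t$ and $\alpha$, the map
$\omega\mapsto e^{-i\alpha}\star(t\cdot\omega)$ preserves measure. By the two
lemmas and Fubini's theorem, almost every $U=U_\omega$ therefore has the
following properties. It carries a nonconstant bounded holomorphic function $f$,
and $E=\partial U$ has locally finite length. Moreover, for almost every
$(t,\alpha)\in U\times[0,2\pi)$, the ray $t+\R_+e^{i\alpha}$ either stays in $U$
or first meets $E$ at a point $\xi$ with $R_\eta(E,\xi)\in\{0,\infty\}$ for all
rational $\eta>0$.

Suppose that almost all these rays stay in $U$. Then $U$ has no exterior points,
so $\C\setminus U=E$ has zero area. Consequently almost every line lies in $U$.
We can exhaust $\C$ by parallelograms with sides on such lines. By
\Cref{thm:gmt}(2), $f$ extends to each of them, contrary to Liouville's theorem.

Hence a set of rays of positive measure meets $E$. By \Cref{thm:gmt}(1), there
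is $\xi\in E$ with $R_\eta(E,\xi)=\infty$ for all rational $\eta>0$. Fix $r>0$
and let $\eta\to0$ in \eqref{eq:flat}, passing to a limit line $\ell$. Then
$E\cap\D(\xi,r)$ has length at least $2r$ and lies in $\ell$ up to a set of zero
length. As $E$ is closed, it contains $\ell\cap\D(\xi,r)$. Thus $\ell$ does not
depend on $r$, and
\[
 \ell\subset E,\qquad\HH^1(E\setminus\ell)=0.
\]
The domain $U$ lies in one of the half-planes $H$ bounded by $\ell$. The set
$H\setminus E$ is connected, and $U$ is open and closed in it. Hence
$U=H\setminus E$.
\end{proof}

\section{The limit family}\label{sec:limit}

For an injective holomorphic map $F:D\to\C^n$ and $p\in[1/2,1]$, put
\[
 I_p(F)=\int_{F(D)}\|e_n\|^p\,\dd V,
\]
where $e_n=\partial/\partial z_n$. In this section we build a scaling system
from maps for which $I_p(F)$ is finite and $p$ tends to $1$.

\subsection{Univalent vector fields}
Let $\YY$ be the set of nonzero $Y\in\OO(\Omega,\C^n)$ such that
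\[
 Y\circ\lambda=\chi_Y(\lambda)Y\quad(\lambda\in\Lambda)
\]
for constants $\chi_Y(\lambda)$ of modulus one. This condition is empty if $D$
is simply connected. The set $\YY\cup\{0\}$ is closed under locally uniform
convergence. For $\gamma\in\Gamma$ define
\[
 \gamma_p^*Y=(\det\gamma')^{2/p}(\gamma')^{-1}(Y\circ\gamma),
\]
using a fixed branch of $\log\det\gamma'$. Up to unimodular constants this is a
right action of $\Gamma$ on $\YY$. For $p=1$ it is a genuine action, which we
write $\gamma^*$. The power of the Jacobian is chosen so that
\begin{equation}\label{eq:weight}
 w_p(Y):=\int_P\|Y\|^p\,\dd V
 \quad\text{satisfies}\quad
 w_p(\gamma_p^*Y)=\int_{\gamma P}\|Y\|^p\,\dd V.
\end{equation}
The function $w_p(Y)$ is positive and jointly continuous in $p$ and $Y\in\YY$.

To $Y\in\YY$ we attach the following system on $\Omega\times\C^*$, in complex
time:
\begin{equation}\label{eq:ode}
 \dot x=aY(x),\qquad\dot a=-\frac{2}{2-p}\,a^2\dv Y(x).
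\end{equation}
It is invariant under the action
$\lambda(x,a)=(\lambda x,\chi_Y(\lambda)^{-1}a)$ of $\Lambda$. We call $Y$
\emph{$p$-univalent} if every solution that can be continued along a closed path
in the time plane returns to the $\Lambda$-orbit of its initial value. This
property is unchanged when $Y$ is multiplied by a constant. It says that the
vector field \eqref{eq:ode} on $(\Omega\times\C^*)/\Lambda$ is univalent in the
sense of Palais \cite{Pal}. The stability of this property under limits, used
below, goes back to Ghys and Rebelo \cite{GR}.

\begin{lemma}\label{lem:univalent}
\leavevmode
\begin{enumerate}
 \item Let $F:D\to\C^n$ be injective and holomorphic, and regard it as a map on
 $\Omega$. Then $Y_{F,p}=(\det F')^{2/p}(F')^{-1}e_n$ belongs to $\YY$, and
 $\gamma_p^*Y_{F,p}$ is $p$-univalent for all $\gamma\in\Gamma$. Moreover,
 \[
  \sum_{\gamma\in\Gamma/\Lambda}w_p(\gamma_p^*Y_{F,p})=I_p(F).
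 \]
 \item If $Y_j$ is $p_j$-univalent, $p_j\to1$ and $Y_j\to Y\ne0$, then $Y$ is
 $1$-univalent.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $J=\det F'$, $X=(F')^{-1}e_n$ and $Y=J^{2/p}X$. Both $J$ and $X$ are
$\Lambda$-invariant, so $Y\in\YY$. Since $e_n$ is divergence free, we have
$\dv(JX)=0$, and hence
\[
 \dv Y=(2/p-1)\,J^{2/p}X(\log J).
\]
It follows that the solutions of \eqref{eq:ode} are given by
\[
 F(x(t))=F(x(0))+c\,t\,e_n,\qquad a(t)=c\,J^{-2/p}(x(t)),\qquad c\in\C^*.
\]
As $F$ is injective on $D$, the field $Y$ is $p$-univalent. The same applies to
$\gamma_p^*Y$, which is a constant multiple of $Y_{F\circ\gamma,p}$. By
\eqref{eq:weight}, the sum equals $\int_D|J|^2\|X\|^p\,\dd V=I_p(F)$.

(2) Suppose that the solution for $Y$ starting at $(x,a)$ continues along a
closed path. For large $j$, so does the solution for $Y_j$, and the endpoints
converge. These endpoints have the form
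$(\lambda_jx,\chi_{Y_j}(\lambda_j)^{-1}a)$. By proper discontinuity,
$\lambda_j$ is a fixed $\lambda$ along a subsequence. Finally,
$\chi_{Y_j}(\lambda)\to\chi_Y(\lambda)$.
\end{proof}

\subsection{An invariant measure}
The normalized translates of $Y_{F,p}$ need not form a normal family. The
following averaging takes the place of a distortion theorem.

\begin{proposition}\label{prop:measure}
Suppose that there are $p_j\to1$ and injective holomorphic maps $F_j:D\to\C^n$
with $I_{p_j}(F_j)<\infty$. Then there is a probability measure $\nu$ on the
$1$-univalent fields $Y$ with $w_1(Y)=1$ such that the measure $\mu$ on $\YY$
defined by
\[
 \int f\,\dd\mu=\int\!\!\int_{\C^*}f(aY)\,\frac{\dd A(a)}{|a|^3}\,\dd\nu(Y)
\]
has the following properties:
\begin{enumerate}
 \item $\mu$ is invariant under $\gamma^*$ for every $\gamma\in\Gamma$;
 \item $\mu\{\sup_K|Y|>c\}<\infty$ for every compact $K\subset\Omega$ and $c>0$.
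\end{enumerate}
\end{proposition}
\begin{proof}
Write $p=p_j$ and $Y_j=Y_{F_j,p}$. For each coset of $\Lambda$ choose a
representative $\beta\in\Gamma$, and place the mass
$w_p(\beta_p^*Y_j)/I_p(F_j)$ at the positive multiple of $\beta_p^*Y_j$ with
$w_p=1$. By \Cref{lem:univalent}, this defines a probability measure $\nu_j$ on
$p$-univalent fields. Reindexing the cosets by $\beta\mapsto\beta\gamma$ gives
\begin{equation}\label{eq:conformal}
 \int g(\gamma_p^*Y)\,w_p(\gamma_p^*Y)\,\dd\nu_j(Y)=\int g\,\dd\nu_j
\end{equation}
for every $\gamma\in\Gamma$ and every function $g\ge0$ on $\YY$ that is
invariant under multiplication by $\C^*$.

Take $g=1$. A neighborhood of a compact set $K\subset\Omega$ is covered by
finitely many translates of $P$, and $|Y|^p$ is plurisubharmonic. Thus
\eqref{eq:weight} and the mean value inequality give
\begin{equation}\label{eq:tight}
 \int\sup_K|Y|^{p_j}\,\dd\nu_j\le C_K,
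\end{equation}
with $C_K$ independent of $j$. Let $K_1\subset K_2\subset\cdots$ exhaust
$\Omega$, and let $b>0$. By Montel's theorem, the fields satisfying
\[
 \sup_{K_i}|Y|\le(1+2^ibC_{K_i})^2\quad\text{for all }i
\]
form a compact set. By \eqref{eq:tight}, its complement has $\nu_j$-measure at
most $1/b$. Prokhorov's theorem therefore gives a subsequence converging weakly
to a probability measure $\nu$ on $\OO(\Omega,\C^n)$.

Each point $Y$ in the support of $\nu$ is a limit of atoms of the $\nu_j$. Hence
$w_1(Y)=1$, and $Y$ is $1$-univalent by \Cref{lem:univalent}(2). Truncating the
integrand in \eqref{eq:tight} and passing to the limit gives
$\int\sup_K|Y|\,\dd\nu\le C_K$. This proves (2), because
\[
 \mu\{\sup\nolimits_K|Y|>c\}=\frac{2\pi}{c}\int\sup_K|Y|\,\dd\nu.
\]

To pass to the limit in \eqref{eq:conformal}, take
\[
 g(Y)=g_0(Y)\,\psi\Bigl(\frac{w_p(Y)}{w_p((\gamma^{-1})_p^*Y)}\Bigr),
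\]
where $g_0\ge0$ is bounded, continuous and $\C^*$-invariant, and $\psi\ge0$ is
continuous with compact support in $\R_+$. Both integrands are then bounded and
continuous on the set of pairs $(p,Y)$ with $w_p(Y)=1$. So the identity holds
for $\nu$ and $p=1$. We now let $\psi$ increase to $1$ and obtain
\[
 \int g_0(\gamma^*Y)\,w_1(\gamma^*Y)\,\dd\nu=\int g_0\,\dd\nu.
\]
This is an equality of finite measures on the metrizable space $\YY/\C^*$, so it
holds for all $\C^*$-invariant Borel functions $g_0\ge0$. Given a Borel function
$f\ge0$ on $\YY$, apply it to
\[
 g_0(Y)=\frac1{w_1(Y)}\int_{\C^*}f(aY)\,\frac{\dd A(a)}{|a|^3}.
\]
The result is $\int f(\gamma^*Y)\,\dd\mu=\int f\,\dd\mu$, which is (1).
\end{proof}

\subsection{The associated scaling system}
From now on we take $p=1$ in \eqref{eq:ode}. Let $\YY_1$ be the set of
$1$-univalent fields, which is closed in $\YY$. For $Y\in\YY_1$ and
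$x\in\Omega$, let $U_{(Y,x)}$ be the set of endpoints of paths from $0$ along
which the solution $(x(t),a(t))$ with initial value $(x,1)$ can be continued. By
univalence, the solution is a single-valued holomorphic map from the domain
$U_{(Y,x)}$ to $(\Omega\times\C^*)/\Lambda$. The condition $t\in U_{(Y,x)}$ is
open in $(Y,x,t)$, and
\begin{equation}\label{eq:domains}
 U_{(a(t)Y,\,x(t))}=U_{(Y,x)}-t,\qquad U_{(Y/c,\,x)}=c\,U_{(Y,x)}.
\end{equation}

\begin{proposition}\label{prop:field}
Under the hypothesis of \Cref{prop:measure}, there is $Y\in\YY_1$ such that, for
almost every $x\in\Omega$, the domain $U_{(Y,x)}$ is a half-plane minus a
relatively closed set of zero length.
\end{proposition}
\begin{proof}
For $\gamma\in\Gamma$ put $J_\gamma=\det\gamma'$. The chain rule gives
\[
 \dv(\gamma^*Y)=J_\gamma^2\,(\dv Y)\circ\gamma+(\gamma^*Y)(\log J_\gamma).
\]
Hence $(\gamma x(t),a(t))$ solves \eqref{eq:ode} for $Y$ if and only if
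$\bigl(x(t),a(t)J_\gamma(x(t))^{-2}\bigr)$ solves it for $\gamma^*Y$. In
particular, $\YY_1$ is invariant under $\gamma^*$. Let $W$ be the quotient of
$\YY_1\times\Omega$ by the action of $\Gamma$ that identifies
\begin{equation}\label{eq:identify}
 (Y,\gamma x)\sim\bigl(J_\gamma(x)^{-2}\gamma^*Y,\,x\bigr).
\end{equation}
The domain $U_{(Y,x)}$ depends only on the class $\omega$ of $(Y,x)$. The
operations
\[
 t\cdot(Y,x)=(a(t)Y,x(t)),\qquad c\star(Y,x)=(Y/c,x)
\]
are well defined on $W$.

The measure $\mu$ satisfies $\mu(cB)=|c|^{-1}\mu(B)$ and is invariant under
$\gamma^*$. Also $\dd V(\gamma x)=|J_\gamma(x)|^2\,\dd V(x)$. Therefore
\eqref{eq:identify} preserves $\mu\times\dd V$. Let $m$ be the induced measure
on $W$, that is, the restriction of $\mu\times\dd V$ to the fundamental domain
$\YY_1\times P$. We check that $(W,m)$ is a scaling system.

Condition (S2) follows from \eqref{eq:domains} and the homogeneity of $\mu$. For
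(S1), fix $Y\in\YY_1$. The vector field \eqref{eq:ode} preserves the locally
defined form $a^{-3/2}\,\dd x_1\wedge\cdots\wedge\dd x_n\wedge\dd a$, since
\[
 \dv_x\bigl(a^{-1/2}Y\bigr)+\partial_a\bigl(-2a^{1/2}\dv Y\bigr)=0.
\]
So its time-$t$ map is a biholomorphism between open subsets of
$(\Omega\times\C^*)/\Lambda$ that preserves $|a|^{-3}\,\dd V(x)\,\dd A(a)$. Its
inverse is the time-$(-t)$ map. Integrating with respect to $\nu$, we see that
$\omega\mapsto t\cdot\omega$ is a measure-preserving bijection between the
corresponding subsets of $(\YY_1\times\Omega)/\Lambda$. It commutes with
$\Gamma/\Lambda$, and (S1) follows.

For (S3), let $K$ be a compact neighborhood of $\overline P$. There is $c>0$ such
that, if $x\in P$ and $\sup_K|Y|\le c$, then the solution starting at $(x,1)$
exists for $|t|<2$. Hence
\[
 m\{\delta\le1\}\le V(P)\,\mu\{\sup\nolimits_K|Y|>c\}<\infty.
\]

Finally, $Y(x)\ne0$ for almost every $(Y,x)$, and then $t\mapsto\pi(x(t))$ is a
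nonconstant bounded holomorphic map on $U_{(Y,x)}$. \Cref{prop:half} and
Fubini's theorem show that $\mu$-almost every $Y$ has the required property.
\end{proof}

\section{From half-planes to automorphisms}\label{sec:flow}

In this section $Y$ is a field as in \Cref{prop:field}. Put
\[
 Z=\{Y=0\},\qquad\Omega^*=\Omega\setminus Z,\qquad U_x=U_{(Y,x)},
\]
and let $\phi_x:U_x\to D$ be the map $t\mapsto\pi(x(t))$. A solution of
\eqref{eq:ode} with $x(0)\in\Omega^*$ stays in $\Omega^*$, because solutions that
meet $Z$ have constant $x(t)$. Our goal is the following statement.

\begin{proposition}\label{prop:complete}
There is a complete holomorphic vector field $X\ne0$ on $\Omega$ such that
$X\circ\lambda\in\R_+X$ for all $\lambda\in\Lambda$.
\end{proposition}

\subsection{The family of half-planes}

\begin{lemma}\label{lem:all}
For every $x\in\Omega^*$, the domain $U_x$ is a half-plane
\[
 H_x=\{t:\Rea(e^{i\theta(x)}t)>-d(x)\},
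\]
and the functions $e^{i\theta}$ and $d$ are continuous on $\Omega^*$.
\end{lemma}
\begin{proof}
Call $x\in\Omega^*$ \emph{good} if $\phi_x$ extends to a holomorphic map $H\to D$
on some half-plane $H\supset U_x$. Almost every point is good by
\Cref{lem:metric}(2). If $x$ is good, lift the extension to $\Phi:H\to\Omega$
with $\Phi(0)=x$. The relation $\dot\Phi=a\,(Y\circ\Phi)$ extends $a$
meromorphically to $H$, and $(\Phi,a)$ solves \eqref{eq:ode} away from the zeros
and poles of $a$. Thus $H\setminus U_x$ is discrete in $H$. In particular, $H$ is
determined by $x$, and we denote it by $H_x$.

Let good points $x_k$ converge to $x\in\Omega^*$. Each compact subset of $U_x$
lies in $H_{x_k}$ for large $k$. From any subsequence we can extract one along
which $H_{x_k}$ converges to a set $H\supset U_x$ that is a half-plane or $\C$.
By \Cref{lem:metric}(1), we may assume that the extended maps converge to an
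extension $H\to D$ of $\phi_x$. As $\phi_x$ is not constant, $H\ne\C$. Hence all
points of $\Omega^*$ are good, and $H_x$ depends continuously on $x$.

The extended map $(x,t)\mapsto\phi_x(t)$ is holomorphic where $t\in U_x$. Near a
point of $H_x\setminus U_x$ it is given by a Cauchy integral over a small circle
in $U_x$, so it is holomorphic there too. Since each $H_x$ is convex, it lifts to
a holomorphic map $\Phi(x,t)\in\Omega$ with $\Phi(x,0)=x$.

It remains to show that $a$ has no zeros or poles in $H_x$. Choose a holomorphic
germ $\sigma:(\C^{n-1},0)\to(\Omega^*,x)$ transverse to $Y$. Put
$\Psi(s,t)=\Phi(\sigma(s),t)$, and define holomorphic functions on $H_x$ by
\[
 g(t)=\det(\partial_t\Psi,\partial_s\Psi)(0,t),\qquad
 b(t)=\det(Y\circ\Psi,\partial_s\Psi)(0,t).
\]
Then $g=ab$ and $g(0)\ne0$. Near $x$ we may use $(s,t)$ as coordinates. The
second components of the solutions then define a function $a$ near $x$, and
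$\partial_t=aY$. Liouville's formula and \eqref{eq:ode} give
\[
 \frac{\dot g}{g}=\dv(aY)=a\dv Y+\frac{\dot a}{a}=\frac{\dot a}{2a}.
\]
Therefore $g^2=g(0)^2a$ on $H_x$, so $a$ has no poles. Combining this with $g=ab$
gives $gb=g(0)^2$. Thus $g$ and $a$ have no zeros.
\end{proof}

\begin{lemma}\label{lem:pluri}
The local branches of $\theta$ are pluriharmonic on $\Omega^*$.
\end{lemma}
\begin{proof}
Let $B\Subset\Omega^*$ be a coordinate ball, and put
$\mathcal U=\{(x,t):x\in B,\ t\in H_x\}$. The solutions define holomorphic maps
$\Phi:\mathcal U\to\Omega$ and $a:\mathcal U\to\C^*$. Let $\psi_D$ and $\psi_B$
be nonnegative continuous plurisubharmonic exhaustions of $D$ and $B$. The
function
\[
 \psi_D(\pi\Phi(x,t))+\bigl|\log|a(x,t)|\bigr|+\psi_B(x)+|t|^2
\]
is plurisubharmonic on $\mathcal U$. On a sublevel set, $(\Phi,a)$ stays in a
compact subset of $(\Omega\times\C^*)/\Lambda$. The solution can therefore be
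continued for a fixed further time $r$, that is, $\D(t,r)\subset H_x$. By the
continuity of $H_x$, the sublevel sets are compact. So $\mathcal U$ is
pseudoconvex.

By Hartogs' theorem, minus the logarithm of the distance to the boundary in the
$t$-direction is plurisubharmonic. This function is
\[
 -\log\bigl(d(x)+\Rea(e^{i\theta(x)}t)\bigr).
\]
Replace $t$ by $ct$, add $\log c$, and let $c\to+\infty$. We find that
$-\log\Rea(e^{i\theta(x)}t)$ is plurisubharmonic wherever
$\Rea(e^{i\theta(x)}t)>0$.

Take a closed affine disc in $B$ on which $\theta$ oscillates by less than $1$.
Choose $h$ holomorphic in its interior such that $\Ima h$ is the harmonic
extension of the boundary values of $\theta$. Substituting $t=e^{-h(x)}$ shows
that $-\log\cos(\theta-\Ima h)$ is subharmonic. It is nonnegative and vanishes on
the boundary circle. Hence $\theta=\Ima h$ on the disc.
\end{proof}

\subsection{Extension across the zero set}
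For $x\in\Omega^*$ consider the ray of tangent vectors
\[
 L(x)=-ie^{-i\theta(x)}\,\R_+Y(x).
\]
By \eqref{eq:domains}, a vector $aY(x)$ lies in $L(x)$ exactly when $U_{(aY,x)}$
has the form $\{\Ima t>-c\}$. In particular, $L$ is $\Lambda$-invariant. A
\emph{local generator} is a holomorphic vector field $X$ without zeros on an open
subset of $\Omega$ such that $X(x)\in L(x)$ whenever $x\in\Omega^*$.

\begin{lemma}\label{lem:generator}
There is an analytic set $Z'\subset Z$ of codimension at least two in $\Omega$
such that local generators exist near every point of $\Omega\setminus Z'$.
\end{lemma}
\begin{proof}
Near a point of $\Omega^*$, \Cref{lem:pluri} gives $\theta=\Ima h$ with $h$
holomorphic, and we take $X=-ie^{-h}Y$.

Let $Z'$ consist of the singular points of $Z$, its components of codimension at
least two, and the points where $Y$ still vanishes after division by the local
greatest common divisor of its entries. Near $y\in Z\setminus Z'$ we can write
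\[
 Y=s^kY_0,\qquad Z=\{s=0\},\qquad\dd s\ne0,\quad Y_0\ne0,\quad k\ge1.
\]
In the variable $a_0=s^ka$, the system \eqref{eq:ode} off $Z$ becomes
\begin{equation}\label{eq:reduced}
 \dot x=a_0Y_0,\qquad
 \dot a_0=-a_0^2\Bigl(2\dv Y_0+k\,\frac{Y_0(s)}{s}\Bigr).
\end{equation}

Suppose that $Y_0(s)\ne0$ at $y$. Let $u\mapsto x(u)$ be the integral curve of
$Y_0$ with $x(0)=y$. Along it $\dd t=\dd u/a_0$, and \eqref{eq:reduced} shows that
$1/a_0$ is $u^k$ times a holomorphic function without zeros. So $t(u)$ has local
degree $k+1\ge2$ at $0$. Join two distinct small values of $u$ with the same
$t(u)$ by a path avoiding $0$. This gives a closed path in the time plane along
which $\pi(x)$ does not return to its initial value, contrary to univalence.

Thus $Y_0(s)$ vanishes on $Z\setminus Z'$. Hence \eqref{eq:reduced} is
holomorphic near $y$ and leaves $Z$ invariant. Its solutions with initial value
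$(x,1)$, for $x$ near $y$, exist on a fixed disc $\D(0,c)$. For $x\notin Z$ they
continue to the half-plane $s(x)^kH_x$. This half-plane therefore contains
\[
 \{t:\Rea(e^{i\theta_0(x)}t)>-c\},\qquad\text{where }\theta_0=\theta-k\arg s.
\]
Let $\phi$ be the projection to $D$ of the solution starting at $(y,1)$. It is
not constant. By \Cref{lem:metric}(1), for each limit value $\zeta$ of
$e^{i\theta_0(x)}$ as $x\to y$, the map $\phi$ extends to
$\{\Rea(\zeta t)>-c\}$ with values in $D$. These extensions agree on overlaps,
which are convex and contain $0$. By Liouville's theorem, some $t_0\in\C$ lies in
none of these half-planes.

It follows that $\Rea(e^{i\theta_0(x)}t_0)<0$ for all $x\notin Z$ near $y$. So
$\theta_0$ has a bounded single-valued branch there, and this branch extends
pluriharmonically across $Z$. Writing $\theta_0=\Ima h_0$, we take
$X=-ie^{-h_0}Y_0$.
\end{proof}

\begin{proof}[Proof of \Cref{prop:complete}]
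The ratio of two local generators is holomorphic and positive, hence locally
constant. Since $Z'$ has codimension at least two, $\Omega\setminus Z'$ is simply
connected. So there is a generator $X$ on all of $\Omega\setminus Z'$, and it
extends holomorphically to $\Omega$. The invariance of $L$ gives
$X\circ\lambda\in\R_+X$.

Let $x\in\Omega^*$, and consider the solution $(x(t),a(t))$ with $x(0)=x$ and
$a(0)Y(x)=X(x)$. It is defined on a half-plane $\{\Ima t>-c\}$ with $c>0$. By
\eqref{eq:domains}, the domain $U_{(a(t)Y,x(t))}$ is a translate of this
half-plane. Hence $\dot x(t)\in L(x(t))$. The ratio of $\dot x(t)$ to $X(x(t))$ is
therefore holomorphic and positive, so it is identically $1$. Thus $x(t)$ is an
integral curve of $X$, defined for all real $t$.

We obtain a one-parameter group $(f_t)_{t\in\R}$ of automorphisms of $\Omega^*$.
By \Cref{lem:metric}(2), each $\pi\circ f_t$ extends to a holomorphic map
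$\Omega\to D$. Lifting it extends $f_t$ to a self-map of $\Omega$. By the
identity theorem, the extensions satisfy the group law and agree with the local
flow of $X$. Hence $X$ is complete.
\end{proof}

\section{Proof of \Cref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of \Cref{thm:main}]
We claim that there is $p\in[1/2,1)$ such that
\begin{equation}\label{eq:infinite}
 I_p(F)=\infty\quad\text{for every injective holomorphic map }F:D\to\C^n.
\end{equation}
Otherwise the hypothesis of \Cref{prop:measure} holds. Then \Cref{prop:field} and
\Cref{prop:complete} provide a vector field as in \Cref{lem:descend}. This
contradicts the discreteness of $\Aut(D)$.

Let $D'=F(D)$ be a bounded realization. Applying \Cref{lem:metric}(1) to affine
discs in $D'$ gives $\|e_n\|\le C/\dist(z,\partial D')$ at each $z\in D'$. So
\eqref{eq:infinite} proves the first assertion, with $\epsilon=1-p$. If we had
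$\udim\partial D'<2n-p$, then for some $q>p$ the $r$-neighborhood of
$\partial D'$ would have volume $O(r^q)$. Summing over dyadic $r$, the integral
would converge.
\end{proof}

\begin{proof}[Proof of \Cref{cor:dichotomy}]
If $\Aut(D)$ is discrete, \Cref{thm:main} gives (2). Otherwise the Lie group
$\Aut(D)$ contains a nontrivial one-parameter subgroup. Its generator lifts to a
complete $\Lambda$-invariant vector field on $\Omega$, and \Cref{lem:descend}
gives (1). The alternatives exclude each other, because a bounded symmetric
domain has a convex realization.
\end{proof}

\begin{proof}[Proof of \Cref{cor:two}]
If $\Aut(D)$ is not discrete, then $\Omega_1$ in \Cref{thm:split} is not a point.
The factor $\Omega_2$ cannot have dimension one, since it would then be a disc.
So $D$ is symmetric, and is biholomorphic to the ball or the bidisc. If $\Aut(D)$
is discrete, \Cref{thm:main} applies. By \cite{Sha}, this is the case for the
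universal cover of a Kodaira fibration.
\end{proof}

\begin{proof}[Proof of \Cref{cor:measure}]
Let $D'=F(D)$ be bounded and polynomially convex, and let $p$ be as in
\eqref{eq:infinite}. For $z'\in\C^{n-1}$, put $O=\{t:(z',t)\in D'\}$. Every
component of $O$ is simply connected.

If $t\in O$ and $r\le\dist(t,\partial O)<2r$, then the boundary of the component
containing $t$ is connected and has diameter at least $2r$. Hence
$\HH^1(\partial O\cap\D(t,3r))\ge r$. Integrating in $t$, we see that the set of
such points has area at most $9\pi r\,\HH^1(\partial O)$. Since $p<1$ and $O$ is
bounded, summation over dyadic $r$ and \Cref{lem:metric}(1) give
\[
 \int_O\|e_n\|^p\,\dd A\le C\,\HH^1\bigl(\partial D'\cap(\{z'\}\times\C)\bigr),
\]
with $C$ independent of $z'$. Eilenberg's inequality \cite[Theorem 7.7]{Mat} now
yields $I_p(F)\le C'\,\HH^{2n-1}(\partial D')$. The left side is infinite by
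\eqref{eq:infinite}.
\end{proof}

\end{document}
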